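\documentclass[a4paper,11pt,oneside,openany,reqno]{amsbook}
\usepackage{amsmath,amssymb,amsthm}

\newtheoremstyle{named}{.75em}{.8em}{}{}{}{}{\newline}
{\thmnumber{#2. }{\scshape\thmname{#1}}\thmnote{ -- {\sffamily #3}}}
\theoremstyle{named}
\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\M}{\mathbb M}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Lift}{\mathrm{Lift}}
\newcommand{\DS}{\mathrm{DS}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
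\newcommand{\cZ}{\mathcal Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title{From sticky configurations to embeddings of polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\chapter*{Abstract}

The Haefliger--Weber theorem decides whether a $k$-dimensional polyhedron embeds in $\RR^m$ by looking at pairs of points, provided $2m\geq 3k+3$. That criterion is known to fail for smaller $m$. We give a criterion which is valid in every codimension at least three.

A finite complex $K$ of dimension $k\leq m-3$ embeds piecewise linearly in $\RR^m$ if and only if there is a homotopy coherent functor
\[ \M(K)\longrightarrow\M(\RR^m) \]
between the categories of sticky configurations which preserves underlying finite sets. It is enough to give the functor on configurations of at most $n$ points, where $(n+1)(m-k-2)\geq m-3$. The case $n=2$ is Weber's embedding theorem.

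\chapter*{Introduction}

An embedding of a polyhedron $K$ in $\RR^m$ sends pairs of distinct points to pairs of distinct points. It therefore gives a $\ZZ/2$-equivariant map from the deleted product of $K$ to $S^{m-1}$. Weber proved that such a map in turn forces $K$ to embed, as long as $2m\geq 3\dim K+3$. Outside this \emph{metastable range} there are counterexamples. The problem considered here is to find the homotopical condition on configurations which replaces Weber's.

One expects to need more than two points, and to have to record how points are forgotten and how they collide. Andrade's category $\M(Y)$ of \emph{sticky configurations} records this for any space $Y$, and it is functorial for injective maps. Writing $\M_{\leq n}(Y)$ for the configurations of at most $n$ points, we prove the following in Theorem~\ref{main}.

\begin{quote}\itshape
Let $K$ be a finite simplicial complex of dimension $k\leq m-3$, and let $n\geq1$ satisfy $(n+1)(m-k-2)\geq m-3$. Then $K$ embeds piecewise linearly in $\RR^m$ if and only if there is a functor of $\infty$-categories $\M_{\leq n}(K)\to\M(\RR^m)$ over the category of finite sets.
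\end{quote}

For $n=1$ the inequality is the general position range $m\geq 2k+1$. For $n=2$ it is the metastable range, and for $n=3$ it reads $3m\geq4k+5$. Every pair with $m-k\geq3$ is covered by some $n$.

The proof starts from Andrade's theorem that sticky configurations in a manifold are equivalent to embedded discs. A functor $\M(K)\to\M(\RR^m)$ thus assigns round discs to the conical open subsets of $K$, up to coherent homotopy. Discs have complements. We cut $K$ into small cells, remove the corresponding discs, and take a homotopy limit over the ways of cutting. This produces the complement that an embedding of $K$ would have, together with the local complement at each simplex. Surgery then turns these spaces into manifolds which fit together around a copy of $K$.

Only the existence of embeddings is treated. We do not classify them up to isotopy, and we do not claim that the inequality is optimal for $n\geq3$.

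\section*{Earlier work and influences}

The deleted product criterion is due to van Kampen, Shapiro and Wu for $m=2k\geq6$. In the metastable range it is due to Haefliger \cite{Hae} for smooth manifolds and to Weber \cite{Web} for polyhedra. Its failure outside that range was shown in \cite{SS}, \cite{FKT} and \cite{SSS}. The survey \cite{Sko} describes this history.

When the source is a smooth manifold, the whole range $m-k\geq3$ is governed by the embedding calculus of Goodwillie, Klein and Weiss \cite{GW,GK}. Boavida de Brito and Weiss recast that calculus in terms of the category of \cite{And}, which they call the configuration category \cite{BW1}. In \cite{BW2} they show that it models locally flat embeddings of manifolds in codimension at least three, under smoothability conditions. For general complexes, the closest work is that of Arone and Krushkal \cite{AK}. They construct a tower of obstructions from configuration spaces and the maps which forget points. These are necessary conditions for embeddability. To our knowledge, no condition on configurations was previously known to be sufficient for general polyhedra below the metastable range.

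Several ideas in the proof come from elsewhere. The description of a complement as a homotopy limit of complements of finite sets is due to Tillmann and Weiss \cite{TW,Til}, who start from an actual embedding. The use of cubical connectivity estimates to desuspend a space goes back to Hopkins \cite{Hop}. Chapter~\ref{ch:extension} is modelled on the towers of \cite{GW} and \cite{GoW}. Chapter~\ref{ch:surgery} adapts the Browder--Casson--Haefliger--Sullivan--Wall method for realizing Poincar\'e embeddings \cite[\S11]{Wal}. The convergence theorems of embedding calculus are not used.

\chapter*{Summary}

Chapter~\ref{ch:terminology} fixes notation and recalls the results we need on cubes and on sticky configurations.

Chapter~\ref{ch:discs} converts a functor $\M_{\leq n}(K)\to\M(\RR^m)$ into a \emph{disc system of width $n$}. Chapter~\ref{ch:extension} shows that, in the stated range, such a system extends to all widths.

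Chapter~\ref{ch:complements} extracts from a disc system a \emph{complement diagram}, which is a diagram of simply connected spaces indexed by the simplices of $K$. Chapter~\ref{ch:surgery} builds an embedding out of any complement diagram.

Chapter~\ref{ch:main} deduces the embedding criterion and examines its first cases.

\chapter{Basic terminology}\label{ch:terminology}

\section*{Introduction and summary}

This chapter collects the background for the proof. Its three sections deal with homotopy limits, with sticky configurations, and with a convenient supply of open subsets of a complex.

\section{Limits and cubes}

\begin{convention}[limits]
Topological categories are regarded as $\infty$-categories. Limits, colimits and fibres of spaces or of chain complexes are always homotopy limits, colimits and fibres. The classifying space of a poset $\cR$ is written $\|\cR\|$, and its poset of non-empty finite chains is written $\Ch(\cR)$.
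\end{convention}

\begin{observation}[localizations]\label{localizations}
A right adjoint is cofinal. A functor with a fully faithful adjoint is a localization, and restriction along a localization does not change limits.

The functor $\min:\Ch(\cR)^\op\to\cR$ is a localization. Indeed, it has a fully faithful adjoint when $\cR$ is a finite total order, and the general case is the colimit over the chains of $\cR$.
\end{observation}

Recall that a cube is \emph{$c$-cartesian} if the map from its initial vertex to the limit of the other vertices is $c$-connected. The notion of a \emph{$c$-cocartesian} cube is dual. We use Theorems 2.5 and 2.6 of \cite{Goo}.

\begin{theorem}[Goodwillie]\label{BM}
Let $\mathcal X$ be a cube of spaces indexed by the subsets of a non-empty finite set $S$. Let $c$ be a non-decreasing function on the non-empty subsets of $S$, with $\infty$ allowed as a value. Let $\mu$ be the minimum of $\sum_\alpha c(S_\alpha)$ over all partitions $\{S_\alpha\}$ of $S$.
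\begin{enumerate}
\item If the face from $\emptyset$ to $S'$ is $c(S')$-cocartesian for each non-empty $S'\subset S$, then $\mathcal X$ is $(1-|S|+\mu)$-cartesian.
\item If the face from $S\setminus S'$ to $S$ is $c(S')$-cartesian for each non-empty $S'\subset S$, then $\mathcal X$ is $(|S|-1+\mu)$-cocartesian.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{confcube}
Let $n\geq2$ and $m\geq3$. The cube of ordered configuration spaces $I\mapsto\Conf(I,\RR^m)$, for $I\subset\{1,\ldots,n\}$, has $(n-1)(m-2)$-connected total fibres.
\end{corollary}
\begin{proof}
Take fibres of the maps which forget the last point. This leaves the $(n-1)$-cube of complements of the subsets of $n-1$ points in $\RR^m$. Its edges are $(m-1)$-connected and its higher faces are cocartesian. By \ref{BM}(1) it is $((n-1)(m-2)+1)$-cartesian.
\end{proof}

\section{Sticky configurations}

\begin{definition}[sticky configurations]
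Let $Y$ be a Hausdorff space. An object of the topological category $\M(Y)$ is an injection $x:S\to Y$ of a finite set. A morphism from $x$ to $x':S'\to Y$ is a map $f:S\to S'$ together with a Moore path in $Y^S$ from $x$ to $x'\circ f$. The path must be \emph{sticky}: two coordinates which agree at some time agree at all later times. Composition is by concatenation.

There is an evident functor from $\M(Y)$ to the category $\Fin$ of finite sets. The full subcategory on the objects with $|S|\leq n$ is $\M_{\leq n}(Y)$.
\end{definition}

Let $\mathbf D_m$ be the little $m$-discs PROP, with the finite sets as objects. The next result is the case of $\RR^m$ of the comparison in \cite[Chapters 5 and 7]{And}. See also \cite[\S3]{BW1} and \cite[\S4]{HE}.

\begin{theorem}[Andrade]\label{andrade}
The $\infty$-category $\M(\RR^m)$ is equivalent over $\Fin$ to the slice $(\mathbf D_m)_{/1}$.
\end{theorem}

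\begin{observation}\label{slice}
We abbreviate $\M=(\mathbf D_m)_{/1}$. The following properties are immediate for little discs.
\begin{enumerate}
\item A morphism of $\M$ which lies over a bijection is invertible. The fibre of $\M$ over $S$ is the space of $S$-tuples of little discs.
\item Every object over a one-point set is terminal.
\item If $x$ lies over $S$, then $\M_{/x}\simeq\M^S$ over $\Fin_{/S}\simeq\Fin^S$.
\end{enumerate}
For a poset $\cR$ with a functor to $\Fin$, we write $\Lift(\cR)$ for the space of functors $\cR\to\M$ over $\Fin$.
\end{observation}

\section{Conical subsets of a complex}

\begin{convention}[the complex]
From now on $K$ is a finite simplicial complex of dimension $k$, with $1\leq k\leq m-3$ and with vertex set $V$. The empty set counts as a simplex, and $|\tau|$ is the number of vertices of a simplex $\tau$. By radial projection we identify $K$ with
\[ \{x\in[0,1]^V:\ \operatorname{supp}(x)\text{ is a simplex and }\|x\|_\infty=1\}. \]
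\end{convention}

\begin{definition}[conical set]
A non-empty open set $B\subset K$ is \emph{conical} if it has a strong deformation retraction $h_s$, $0\leq s\leq1$, onto a point, such that $h_s$ is injective for $s<1$. We fix one such contraction for each conical set and call its end point the \emph{apex}.
\end{definition}

\begin{construction}[cells and stars]\label{cells}
Let $T\subset(0,1)$ be finite and non-empty. Put
\[ K_T=\{x\in K: x_v\notin T\text{ for all }v\}. \]
A \emph{$T$-cell} is a non-empty set $K\cap\prod_v J_v$, where each $J_v$ is a component of $[0,1]\setminus T$. Thus $K_T$ is the disjoint union of the $T$-cells. For a non-empty simplex $\tau$, put
\[ U_{\tau,T}=\{x\in K: x_v>\min T\text{ for all }v\in\tau\}. \]
Each $T$-cell is either contained in $U_{\tau,T}$ or disjoint from it.
\end{construction}

\begin{lemma}\label{conical}
The $T$-cells and the sets $U_{\tau,T}$ are conical. In particular, conical sets form a basis of $K$.
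\end{lemma}
\begin{proof}
For $U_{\tau,T}$, let $e$ be the indicator function of $\tau$. For a cell, choose $e_v\in J_v$, with $e_v=0$ if $0\in J_v$ and $e_v=1$ if $1\in J_v$. In both cases put
\[ h_s(x)=\frac{(1-s)x+se}{\|(1-s)x+se\|_\infty}. \]
The support of $e$ lies in that of $x$, so $h_s(x)\in K$. For a cell the denominator is $1$, so $h_s$ preserves the cell. For $U_{\tau,T}$ the coordinates in $\tau$ do not decrease, so $h_s$ preserves $U_{\tau,T}$.

Suppose that $s<1$ and $(1-s)x+se=\lambda((1-s)x'+se)$, where by symmetry $\lambda\geq1$. Then $x\geq\lambda x'$ in each coordinate. Hence $\lambda=1$ and $x=x'$.

Finally, a point lies in arbitrarily small cells: take $T$ fine and disjoint from its coordinates.
\end{proof}

\chapter{Disc systems}\label{ch:discs}

\section*{Introduction and summary}

Here we trade sticky configurations for nested families of round discs. The first section defines disc systems. The second obtains one from a functor between categories of sticky configurations.

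\section{Nests}

\begin{definition}[nest]
A \emph{nest} is a finite set $F$ of conical subsets of $K$, any two of which are disjoint or comparable by inclusion. Its minimal members are its \emph{leaves}. Its \emph{width} is the number of leaves, which is also the largest number of pairwise disjoint members.

For $1\leq n\leq\infty$, let $\cN_n$ be the poset of nests of width at most $n$, ordered by inclusion.
\end{definition}

\begin{definition}[disc system]
For a nest $F$, let $X(F)$ be the space of families $(D_B)_{B\in F}$ of closed round discs in the open unit disc of $\RR^m$ such that
\[ B\subsetneq B'\Rightarrow D_B\subset\operatorname{int}D_{B'},\qquad B\cap B'=\emptyset\Rightarrow D_B\cap D_{B'}=\emptyset. \]
Forgetting discs makes $X$ a functor on $\cN_\infty^\op$. A \emph{disc system of width $n$} is a point of
\[ \DS_n=\lim_{F\in\cN_n^\op}X(F). \]
Note that $\DS_\infty$ is the limit of the tower formed by the $\DS_n$.
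\end{definition}

\section{Disc systems from sticky configurations}

Let $\cP$ be the poset of finite sets of pairwise disjoint conical sets, where $a\leq b$ if each member of $a$ lies in a member of $b$. It maps to $\Fin$ by $a\mapsto a$. For a nest $F$, let $\cP(F)\subset\cP$ consist of the $a$ with $a\subset F$.

\begin{lemma}\label{apex}
There is a functor $\cP\to\M(K)$ over $\Fin$.
\end{lemma}
\begin{proof}
Let $x_a:a\to K$ be the configuration of apexes. Form a topological category $\widetilde\cP$ with the same objects as $\cP$. For $a\leq b$, its morphisms $a\to b$ are the morphisms $x_a\to x_b$ in $\M(\bigcup b)$, and otherwise there are none. It maps to both $\cP$ and $\M(K)$ over $\Fin$. So it suffices to show that these morphism spaces are contractible.

We may restrict to paths $\gamma$ of length one. Let $h_s$ denote the chosen contractions of the members of $b$, acting on all coordinates. The homotopy $t\mapsto h_{st}(\gamma(t))$, followed by the homotopy $t\mapsto h_t(\gamma((1-s)t))$, deforms $\gamma$ to the path $t\mapsto h_t(x_a)$. End points stay fixed. All these paths are sticky, because $h_s$ is injective for $s<1$.
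\end{proof}

A point of $X(F)$ assigns to each $a\in\cP(F)$ a tuple of little discs, and to each $a\leq b$ a morphism of $\mathbf D_m$, in a strictly functorial way. The passage from strict functors to homotopy coherent ones gives a map $X(F)\to\Lift(\cP(F))$, natural in $F$.

\begin{lemma}\label{segal}
The map $X(F)\to\Lift(\cP(F))$ is an equivalence.
\end{lemma}
\begin{proof}
We use induction on the size of $F$. Both sides are contractible if $F$ is empty. Otherwise, let $B_1,\ldots,B_r$ be the maximal members, and let $F_i$ consist of the members strictly inside $B_i$. Then
\[ \cP(F)=\prod_i\cP(F_i)^{\triangleright}, \]
where $\triangleright$ adjoins a greatest element. Evaluation at the greatest element $\{B_1,\ldots,B_r\}$ maps both sides to the space of $r$-tuples of disjoint discs. On the left, the fibre over $x$ is $\prod_iX(F_i)$.

On the right, the fibre is the space of functors $\cP(F)\to\M_{/x}\simeq\M^r$ over $\Fin^r$. Such functors automatically preserve the terminal object, by \ref{slice}(1). The $i$-th component lies over a functor to $\Fin$ which factors through the projection $\cP(F)\to\cP(F_i)^\triangleright$. This projection is a localization, as the other factors are contractible. By \ref{slice}(1) and (2), the space of $i$-th components is therefore
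\[ \Lift(\cP(F_i)^\triangleright)\simeq\Lift(\cP(F_i)). \]
So the map on fibres is an equivalence by induction.
\end{proof}

\begin{proposition}\label{todiscs}
If there is a functor $\M_{\leq n}(K)\to\M(\RR^m)$ over $\Fin$, then $\DS_n$ is non-empty.
\end{proposition}
\begin{proof}
Let $\cP_{\leq n}\subset\cP$ consist of the $a$ with at most $n$ members. By \ref{apex} and \ref{andrade} we obtain a point of $\Lift(\cP_{\leq n})$. If $F$ has width at most $n$ then $\cP(F)\subset\cP_{\leq n}$. Restriction thus gives a point of $\lim_{\cN_n^\op}\Lift(\cP(F))$, which is $\DS_n$ by \ref{segal}.
\end{proof}

\chapter{Extension of disc systems}\label{ch:extension}

\section*{Introduction and summary}

We fix $n\geq2$ and a point $\xi\in\DS_{n-1}$, and ask whether $\xi$ lifts to $\DS_n$. The first section writes the space of lifts as a limit of highly connected spaces. The second bounds the cohomological dimension of that limit by $nk$.

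\section{The space of extensions}

\begin{definition}[branched nest]
Let $\cZ$ be the poset of nests of width exactly $n$. The \emph{weight} of a member of $F\in\cZ$ is the number of leaves which it contains. We call $F$ \emph{branched} if some member has weight different from $1$ and $n$. The branched nests form a subposet $\cZ_0$.
\end{definition}

\begin{observation}\label{weights}
If $F\subset F'$ in $\cZ$, then each leaf of $F$ contains exactly one leaf of $F'$. So a member of $F$ has the same weight in $F$ and in $F'$. In particular, $\cZ_0$ is closed upwards.
\end{observation}

For a nest $F$, let $\cJ(F)$ be the poset of its subnests of width less than $n$. Let $\Phi(F)$ be the fibre of
\[ X(F)\longrightarrow\lim_{F'\in\cJ(F)^\op}X(F') \]
over the point determined by $\xi$. The target is the right Kan extension of $X$ from $\cN_{n-1}^\op$. Hence the fibre of $\DS_n\to\DS_{n-1}$ over $\xi$ is the limit of $\Phi$ over $\cN_n^\op$. Since $\Phi$ is contractible on $\cN_{n-1}$, it is right Kan extended from $\cZ^\op$. So that fibre is $\lim_{\cZ^\op}\Phi$.

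\begin{lemma}\label{layers}
If $F\in\cZ$ is branched, then $\Phi(F)$ is contractible. Otherwise, $\Phi(F)$ is a total fibre of the cube in \ref{confcube}. An inclusion between unbranched nests in $\cZ$ induces an equivalence on $\Phi$.
\end{lemma}
\begin{proof}
Suppose that $B\in F$ has weight $p$, with $1<p<n$. Adding $B$ to $F'\in\cJ(F)$ either leaves the set of leaves unchanged, or makes $B$ a leaf. In the second case the new width is at most $n-p+1<n$. So the inclusion of the subposet $\cJ_B\subset\cJ(F)$ of nests containing $B$ has a left adjoint, and we may compute the limit over $\cJ_B^\op$.

For a subnest $F'$ containing $B$, let $F'_{\rm in}$ consist of the members strictly inside $B$, and let $F'_{\rm out}$ be the rest. Rescaling $D_B$ gives a natural homeomorphism
\[ X(F')\cong X(F'_{\rm in})\times X(F'_{\rm out}). \]
The functor $F'\mapsto F'_{\rm in}$, from $\cJ_B$ to the poset of all subsets of $F_{\rm in}$, has a fully faithful left adjoint. It is given by adding $B$, which is allowed because $p<n$. The functor $F'\mapsto F'_{\rm out}$, to the poset of subsets of $F_{\rm out}$ containing $B$, has the inclusion as a fully faithful left adjoint. By \ref{localizations}, the limits of the two factors are $X(F_{\rm in})$ and $X(F_{\rm out})$. Their product is $X(F)$, so $\Phi(F)$ is contractible.

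Now let $F$ be unbranched. It is the union of a possibly empty chain $F_0$ of members of weight $n$, and of chains $F_1,\ldots,F_n$ of members of weight one, one chain for each leaf. For $I\subset\{1,\ldots,n\}$ put $F_I=F_0\cup\bigcup_{i\in I}F_i$. On proper subsets $I$, the functor $I\mapsto F_I\in\cJ(F)$ is right adjoint to $F'\mapsto\{i\geq1:F'\cap F_i\neq\emptyset\}$. So $\Phi(F)$ is a total fibre of the cube $I\mapsto X(F_I)$.

Choose one member of each of $F_1,\ldots,F_n$. Taking the centres of their discs gives equivalences $X(F_I)\to\Conf(I,\RR^m)$, natural in $I$. For an inclusion of unbranched nests, we can make the same choices for both nests. This proves the last assertion.
\end{proof}

\section{Cohomological dimension}

Let $\Omega_n$ be the open subset of the symmetric power $K^n/\Sigma_n$ where not all the points coincide. Let $j:\Omega_n^\circ\to\Omega_n$ be the inclusion of the unordered configuration space.

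\begin{lemma}\label{dimension}
Let $\Lambda$ be a functor from $\cZ^\op$ to abelian groups which vanishes on branched nests and inverts inclusions between unbranched nests. Then there is a locally constant sheaf $\cL$ on $\Omega_n^\circ$, whose stalks are values of $\Lambda$ on unbranched nests, such that
\[ {\lim}^s\Lambda\cong H^s(\Omega_n;j_!\cL). \]
In particular, $\lim^s\Lambda=0$ for $s>nk$.
\end{lemma}
\begin{proof}
\emph{Step 1.} Let $F^\circ\subset F$ consist of the members of weight one. By \ref{weights}, $\widetilde\Lambda(F)=\Lambda(F^\circ)$ is a local system on $\cZ$. The map $\Lambda\to\widetilde\Lambda$ is an isomorphism off $\cZ_0$. The standard cochain complex for $\lim^*\Lambda$ is the product, over chains of nests, of the value of $\Lambda$ at the least nest. That nest is branched exactly when the whole chain lies in $\cZ_0$. Hence
\[ {\lim}^*\Lambda=H^*(\|\cZ\|,\|\cZ_0\|;\widetilde\Lambda). \]

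\emph{Step 2.} Let $\cW$ be the poset of those $a\in\cP$ with at least two members, equipped with positive integer weights of sum $n$. Here $a\leq b$ if this holds in $\cP$ and the weights of $b$ are obtained by adding up those of $a$. Let $\cG\subset\cW$ be the part where all weights are one. It is closed downwards. Let $\cC\subset\Ch(\cW)$ consist of the chains whose least element is in $\cG$. Let $\cC_0\subset\cC$ consist of those not contained in $\cG$.

Taking the union of a chain defines a map of pairs $u:(\cC,\cC_0)\to(\cZ,\cZ_0)$. We claim that it is an equivalence on classifying spaces. For $F\in\cZ$, let $a_F\in\cG$ be the set of leaves. Let $b_F\in\cW$ be the set of members which are maximal among those of weight less than $n$. If $u(c)\subset F$, then every element of $c$ lies between $a_F$ and $b_F$. So the inclusions
\[ c\ \subset\ c\cup\{a_F,b_F\}\ \supset\ \{a_F,b_F\} \]
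contract the poset $\{c\in\cC:u(c)\subset F\}$. If $F$ is branched then $b_F\notin\cG$, and they also contract $\{c\in\cC_0:u(c)\subset F\}$. The claim follows from Quillen's Theorem A.

\emph{Step 3.} The space $\|\cC\|$ is the derived neighbourhood of the full subcomplex $\|\cG\|$ in $\|\cW\|$, and $\|\cC_0\|$ is its frontier. So $u^*\widetilde\Lambda$ is determined by its restriction to $\cG$. Let $\Lambda'$ be the functor on $\cW^\op$ which extends that restriction by zero.

The pair $(\|\cC\|,\|\cC_0\|)$ has one relative cell for each $c\in\cC$, namely the part of the simplex $c$ which lies in the neighbourhood. Its cellular cochain complex with coefficients in $u^*\widetilde\Lambda$ is the standard complex for $\lim^*\Lambda'$. Thus $\lim^*\Lambda\cong\lim^*\Lambda'$.

\emph{Step 4.} For $a\in\cW$, let $O_a\subset\Omega_n$ be the open set where each member of $a$ contains as many points as its weight, counted with multiplicity. For each $z\in\Omega_n$, the poset $\{a:z\in O_a\}$ is directed downwards, since conical sets form a basis. Checking on stalks, the constant sheaf $\ZZ$ is therefore the homotopy colimit of the sheaves $\ZZ_{O_a}$. So for any sheaf $\mathcal F$,
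\[ R\Gamma(\Omega_n;\mathcal F)\simeq\lim_{a\in\cW^\op}R\Gamma(O_a;\mathcal F). \]
For $a\in\cG$, the set $O_a$ is contractible and lies in $\Omega_n^\circ$. Hence $\|\cG\|\simeq\Omega_n^\circ$ by \cite[A.3.1]{Lur}, and our local system on $\cG$ defines a locally constant sheaf $\cL$. For these $a$ we have $R\Gamma(O_a;j_!\cL)=\Lambda'(a)$.

For $a\notin\cG$, the contractions of the members of $a$ give a homotopy $h:O_a\times[0,1]\to O_a$ with
\[ h^{-1}(\Omega_n^\circ)=(O_a\cap\Omega_n^\circ)\times[0,1). \]
On each segment $\{z\}\times[0,1]$, the sheaf $h^*j_!\cL$ is zero or is the extension by zero of a constant sheaf on $[0,1)$. It has no cohomology there. By proper base change it has none on $O_a\times[0,1]$. Since $h$ starts at the identity, $R\Gamma(O_a;j_!\cL)=0$.

We conclude that $\lim^*\Lambda'\cong H^*(\Omega_n;j_!\cL)$. The last assertion holds because $\Omega_n$ is open in a polyhedron of dimension $nk$.
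\end{proof}

\begin{proposition}\label{extend}
If $n\geq2$ and $n(m-k-2)\geq m-3$, then $\DS_n\to\DS_{n-1}$ is surjective on components.
\end{proposition}
\begin{proof}
By \ref{layers} and \ref{confcube}, the values of $\Phi$ are $(n-1)(m-2)$-connected, and in particular simply connected. Lift a point through the limits of the Postnikov sections of $\Phi$. The obstructions lie in the groups
\[ {\lim}^{s+1}\pi_s\Phi,\qquad s\geq(n-1)(m-2)+1. \]
The hypothesis says that $nk\leq(n-1)(m-2)+1$. So these groups vanish by \ref{layers} and \ref{dimension}, and $\lim\Phi$ is non-empty.
\end{proof}

\chapter{Complement diagrams}\label{ch:complements}

\section*{Introduction and summary}

If $K$ lies in $S^m$, then each simplex has a local complement, whose homology is dictated by Alexander duality. The first section axiomatizes the resulting diagram. The other two construct such a diagram from a disc system alone.

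\section{The notion of complement diagram}

\begin{definition}[complement diagram]\label{diagram}
Let $\Gamma(\emptyset)$ be the augmented simplicial cochain complex of $K$. It has one generator $\rho^*$ for each simplex $\rho$, including the empty one. We regard it as a chain complex with $\rho^*$ in degree $m-|\rho|$. Let $\Gamma(\tau)$ be the subcomplex spanned by the $\rho^*$ with $\rho\supset\tau$.

A \emph{complement diagram} is a contravariant functor $E$ from the poset of all simplices of $K$ to simply connected spaces, such that the reduced chains $\widetilde C_*E$ are equivalent to $\Gamma$ as a diagram of chain complexes.
\end{definition}

\section{Complements of discs}

Fix a point of $\DS_\infty$ and distinct numbers $t_1,t_2,\ldots$ in $(0,1)$. Let $\cR$ be the poset of pairs $(\tau,T)$, where $\tau$ is a simplex and $T$ is a non-empty finite subset of $\{t_1,t_2,\ldots\}$. The order is
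\[ (\tau,T)\leq(\tau',T')\iff\tau\supset\tau'\text{ and }T\subset T'. \]

\begin{construction}[the functor $G$]\label{G}
Let $q=(\tau,T)\in\cR$. If $\tau\neq\emptyset$, let $\mathcal A_q$ be the set of $T$-cells inside $U_q=U_{\tau,T}$, and put $F_q=\mathcal A_q\cup\{U_q\}$. If $\tau=\emptyset$, let $F_q=\mathcal A_q$ be the set of all $T$-cells. To a family of discs $D\in X(F_q)$ we associate the space
\[ C_q(D)=D_{U_q}\setminus\bigcup_{A\in\mathcal A_q}\operatorname{int}D_A, \]
where $D_{U_q}$ stands for $S^m=\RR^m\cup\infty$ if $\tau=\emptyset$. This space is equivalent to a wedge of $(m-1)$-spheres. That includes the case where $U_q$ is itself a cell, when $C_q(D)=\partial D_{U_q}$.

Suppose $q\leq q'$. Then $U_q\subset U_{q'}$, reading $U_q=K$ for the empty simplex. Moreover, each cell in $\mathcal A_{q'}$ either lies in a cell of $\mathcal A_q$ or is disjoint from $U_q$. It follows that $F_c=\bigcup_{q\in c}F_q$ is a nest for each chain $c$ in $\cR$. It also follows that
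\[ C_q(D)\subset C_{q'}(D)\qquad\text{for }D\in X(F_c)\text{ and }q\leq q'\text{ in }c. \]

Let $\widetilde X(c)\to X(F_c)$ be the fibre bundle with fibre $C_{\min c}(D)$ over $D$. By the inclusion above, this is a map of functors on $\Ch(\cR)^\op$. Take its fibre over the point of $\lim_cX(F_c)$ given by the disc system. The resulting functor inverts each inclusion of chains with the same minimum. By \ref{localizations} it descends to a functor $G$ from $\cR$ to spaces, with $G(q)\simeq C_q(D)$.
\end{construction}

For a non-empty simplex $\tau$, let $K^\tau$ be the subcomplex of simplices which do not contain $\tau$. For a non-empty open set $Y\subset K$, define complexes of singular cochains
\[ \Gamma_Y(\tau)=C^{m-1-*}(Y,Y\cap K^\tau),\qquad\Gamma_Y(\emptyset)=C^{m-1-*}(Y)/\ZZ\cdot1. \]
The comparison of singular and simplicial cochains gives $\Gamma_K\simeq\Gamma$.

\begin{lemma}\label{chains}
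There is an equivalence $\widetilde C_*G(\tau,T)\simeq\Gamma_{K_T}(\tau)$ of functors on $\cR$.
\end{lemma}
\begin{proof}
We show that both sides have homology only in degree $m-1$, and that the two homology functors agree.

Let $q=(\tau,T)$. The group $H_{m-1}G(q)$ is generated by the oriented spheres $\partial D_A$, for $A\in\mathcal A_q$. They form a basis if $\tau\neq\emptyset$. If $\tau=\emptyset$, the only relation is that their sum vanishes. For $q\leq q'$, the class of $\partial D_A$ maps to the sum of the $\partial D_{A'}$ over the cells $A'\in\mathcal A_{q'}$ inside $A$.

Let $\tau\neq\emptyset$. A cell in $\mathcal A_q$ misses $K^\tau$. Any other $T$-cell $A$ has the point $e$ of \ref{conical} in $K^\tau$, and the contraction given there preserves $A\cap K^\tau$. So $(K_T,K_T\cap K^\tau)$ has cohomology only in degree zero, with basis the indicator functions of the cells in $\mathcal A_q$. For $\tau=\emptyset$ we get all locally constant functions on $K_T$, modulo the constants. Sending $\partial D_A$ to the indicator function of $A$ is therefore a natural isomorphism.
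\end{proof}

\begin{observation}\label{cover}
A point of $K$ has at most $k$ coordinates in $(0,1)$. Hence any $k+1$ of the open sets $K_{\{t\}}$ cover $K$. Their finite intersections are the sets $K_T$.
\end{observation}

\section{Passage to the limit}

\begin{lemma}\label{faces}
Let $T$ and $S$ be disjoint non-empty finite subsets of $\{t_1,t_2,\ldots\}$. The cube $S'\mapsto G(\tau,T\cup S')$, for $S'\subset S$, is $(1+\lceil|S|/k\rceil)$-cartesian.
\end{lemma}
\begin{proof}
All the spaces in the cube are $(m-2)$-connected. So are their colimits over contractible posets. Hence every face is $(m-2)$-cocartesian.

Suppose $|S'|>k$. By \ref{cover}, the sets $K_{T\cup\{t\}}$ with $t\in S'$ cover $K_T$. By \ref{chains} and Mayer--Vietoris, the face from $\emptyset$ to $S'$ becomes cartesian, and hence cocartesian, on applying $\widetilde C_*$. As the spaces involved are simply connected, that face is cocartesian.

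Apply \ref{BM}(1) with $c(S')=m-2$ for $|S'|\leq k$ and $c(S')=\infty$ otherwise. A partition with finite sum has $b$ blocks, where $bk\geq|S|$. Since $m-2\geq k+1$,
\[ 1-|S|+b(m-2)\geq1+b\geq1+\lceil|S|/k\rceil.\qedhere \]
\end{proof}

\begin{proposition}\label{tocomplement}
If $\DS_\infty$ is non-empty, then a complement diagram exists.
\end{proposition}
\begin{proof}
Put $E(\tau)=\lim_TG(\tau,T)$. This is contravariant in $\tau$. Fix $\tau$, and let $P_r$ be the limit over the non-empty subsets $T$ of $\{t_1,\ldots,t_r\}$, so that $E(\tau)=\lim_rP_r$.

The map $P_{r+1}\to P_r$ is a base change of
\[ G(\tau,\{t_{r+1}\})\longrightarrow\lim_{\emptyset\neq T\subset\{t_1,\ldots,t_r\}}G(\tau,T\cup\{t_{r+1}\}). \]
By \ref{faces} it is $(1+\lceil r/k\rceil)$-connected, and so at least $2$-connected. Since $P_1$ is simply connected, so are all the $P_r$ and $E(\tau)$. Moreover, the connectivity of $E(\tau)\to P_r$ tends to infinity with $r$.

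Placing $P_r$ at the empty set gives a cartesian $r$-cube. Its proper faces containing the terminal vertex are covered by \ref{faces}. By \ref{BM}(2), the cube is at least $(r-1+\lceil r/k\rceil)$-cocartesian. A $c$-cocartesian $r$-cube of chain complexes is $(c-r+1)$-cartesian. Therefore the map
\[ \widetilde C_*P_r\longrightarrow\lim_{\emptyset\neq T\subset\{t_1,\ldots,t_r\}}\widetilde C_*G(\tau,T) \]
is $\lceil r/k\rceil$-connected. For $r>k$ its target is $\Gamma_K(\tau)$, by \ref{chains}, \ref{cover} and Mayer--Vietoris. Letting $r$ grow, we find that both maps in
\[ \widetilde C_*E(\tau)\longrightarrow\lim_T\Gamma_{K_T}(\tau)\longleftarrow\Gamma_K(\tau) \]
are equivalences. They are natural in $\tau$.
\end{proof}

\chapter{Surgery on complement diagrams}\label{ch:surgery}

\section*{Introduction and summary}

Let $E$ be a complement diagram, and write $d(\tau)=m-|\tau|$. The first section completes $E$ to a Poincar\'e ad, that is, a Poincar\'e complex with faces \cite[\S2]{Wal}. The second replaces the faces by topological manifolds. The third finds $K$ as the complex dual to a family of balls.

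\section{A Poincar\'e ad}

\begin{construction}
Each $E(\tau)$ is simply connected with finitely generated homology, so it is equivalent to a finite complex. Using mapping cylinders, by decreasing induction on $|\tau|$, we may assume that the $E(\tau)$ are subcomplexes of a finite complex $E(\emptyset)$ with
\[ E(\tau)\cap E(\rho)=E(\tau\cup\rho). \]
Here the right side is empty if $\tau\cup\rho$ is not a simplex. Again by decreasing induction, define
\begin{align*}
\partial E(\tau)&=\bigcup_{\rho\supsetneq\tau}E(\rho),& N(\tau)&=\bigcup_{\rho\supsetneq\tau}Q(\rho),\\
\partial Q(\tau)&=E(\tau)\cup_{\partial E(\tau)}N(\tau),& Q(\tau)&=\text{the cone on }\partial Q(\tau).
\end{align*}
These unions are homotopy colimits. We view $Q(\emptyset)$ as an ad whose facets are $E(\emptyset)$ and the $Q(v)$, for $v\in V$. Its non-empty faces are the $Q(\tau)$ and the $E(\tau)$.
\end{construction}

\begin{proposition}\label{ad}
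Each $\partial Q(\tau)$ is equivalent to $S^{d(\tau)}$. Moreover, $Q(\emptyset)$ is an oriented Poincar\'e ad, in which $Q(\tau)$ has dimension $d(\tau)+1$ and $E(\tau)$ has dimension $d(\tau)$.
\end{proposition}
\begin{proof}
The maps $E(\rho)\to Q(\rho)$ are $2$-connected. So is their colimit $\partial E(\tau)\to N(\tau)$, and so is its pushout $E(\tau)\to\partial Q(\tau)$. Thus $\partial Q(\tau)$ is simply connected.

As the $Q(\rho)$ are contractible, $C_*(Q(\rho),E(\rho))\simeq\Gamma(\rho)[1]$ naturally in $\rho$. The diagram $\Gamma$ is built by freely attaching one generator $\rho^*$ at each $\rho$. Its homotopy colimit over $\rho\supsetneq\tau$ is therefore the span of the $\rho^*$ with $\rho\supsetneq\tau$. After the shift, this span computes $C_*(N(\tau),\partial E(\tau))$. Taking the cofibre gives
\[ C_*(Q(\tau),\partial Q(\tau))\simeq\ZZ\cdot\tau^*,\quad\text{in degree }d(\tau)+1. \]
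This proves the first assertion, and provides fundamental classes $[Q(\tau)]$ for which the pairs $(Q(\tau),\partial Q(\tau))$ satisfy duality.

The differential of $\tau^*$ is $\sum_v\pm(\tau\cup v)^*$. So the boundary of $[Q(\tau)]$ induces $\pm[Q(\tau\cup v)]$ on each face $Q(\tau\cup v)$. Let $[E(\tau)]$ be the class which it induces on $(E(\tau),\partial E(\tau))$.

It remains to prove duality for this last pair. Integer coefficients suffice, because $E(\tau)$ is simply connected. By decreasing induction, the $Q(\rho)$ with $\rho\supsetneq\tau$ are Poincar\'e ads with compatible orientations. Gluing them along their common faces \cite[\S2]{Wal} shows that $(N(\tau),\partial E(\tau))$ is a Poincar\'e pair of dimension $d=d(\tau)$. Its fundamental class is induced by that of $\partial Q(\tau)$.

Dropping $\tau$ from the notation, cap products map the cohomology sequence of $(\partial Q,E)$ to the homology sequence of $(\partial Q,N)$. The maps
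\[ H^i(N,\partial E)\to H_{d-i}(N),\qquad H^i(\partial Q)\to H_{d-i}(\partial Q) \]
are isomorphisms. By the five lemma, so is $H^i(E)\to H_{d-i}(E,\partial E)$.
\end{proof}

\section{Realization by manifolds}

All normal maps below have degree one, and their sources are compact topological manifolds. We quote the following from \cite[\S\S3, 10, 13A]{Wal}, \cite{KS} and \cite[Chapters 9 and 11]{FQ}.

\begin{theorem}[simply connected surgery]\label{surgery}
Let $(Q;E,N)$ be a finite Poincar\'e triad with $Q$ and $E$ simply connected. Let $f$ be a normal map to it which is a homotopy equivalence of pairs over $(N,\partial N)$.
\begin{enumerate}
\item If $\dim Q\geq6$, then $f$ is normally bordant, relative to $N$, to a homotopy equivalence of triads.
\item In every dimension, the normal maps which agree with $f$ over $N$ are classified, up to normal bordism relative to $N$, by $[(Q,N),(G/\mathrm{Top},*)]$. The space $G/\mathrm{Top}$ is simply connected.
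\end{enumerate}
Let $g$ be a normal map to a simply connected finite Poincar\'e pair which is a homotopy equivalence on the boundary.
\begin{enumerate}
\item[(3)] In dimension $5$, $g$ is normally bordant relative to the boundary to a homotopy equivalence. The same holds in dimension $4$ if the source and target have equal signatures.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{balls}
There is a homotopy equivalence of ads from a compact topological manifold ad to $Q(\emptyset)$, in which the face $W(\tau)$ over $Q(\tau)$ is a ball of dimension $d(\tau)+1$ for every $\tau$.
\end{proposition}
\begin{proof}
Since $Q(\emptyset)$ is contractible, its Spivak fibration is trivial. Transversality gives a normal map of ads $f$ to $Q(\emptyset)$. We treat the simplices in order of decreasing size. At the step for $\tau$, we make $f$ an equivalence over $Q(\tau)$ and $E(\tau)$, with $W(\tau)$ a ball.

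At the start of this step, $f$ is an equivalence over $(N(\tau),\partial E(\tau))$, by gluing. It is even a simple equivalence, as all faces are simply connected. It suffices to find a normal bordism over the triad $(Q(\tau);E(\tau),N(\tau))$, relative to $N(\tau)$. Indeed, using collars, such a bordism extends to a normal bordism of the whole ad. The extension is a product over $Q(\rho)$ and $E(\rho)$ unless $\rho\subset\tau$, so earlier steps are not undone.

Put $d=d(\tau)$. Since $k\leq m-3$, we have $d\geq2$, and the link of $\tau$ has dimension at most $d-3$.

\emph{The case $d\geq5$.} Apply \ref{surgery}(1).

\emph{The case $d=4$.} Both $\partial W(\tau)$ and $\partial Q(\tau)$ have signature zero, and $f$ is an equivalence over $N(\tau)$. By additivity, the source and target of the normal map over $E(\tau)$ have equal signatures. Apply \ref{surgery}(3), first over $E(\tau)$ and then over $Q(\tau)$.

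In these two cases, $W(\tau)$ becomes a contractible manifold of dimension at least $5$ bounded by a homotopy sphere. It is a ball, by the topological Poincar\'e theorem in dimensions at least $4$ and the Schoenflies theorem.

\emph{The case $d\leq3$.} The link of $\tau$ consists of $r\geq0$ points, so $N(\tau)$ has $r$ components, each contractible. By \ref{surgery}(2) there is only one normal bordism class relative to $N(\tau)$. So we need only extend the given equivalence over $N(\tau)$ to an equivalence of triads with source a ball. If $r=0$, take the cone on an equivalence $S^d\to\partial Q(\tau)=E(\tau)$.

If $r>0$, then $d=3$. By the earlier steps, the manifold over $N(\tau)$ is a disjoint union of $r$ oriented $3$-balls. Embed them in $S^3$ in the standard way, preserving orientations, and let $H$ be the complement of their interiors. Up to homotopy, $H$ is obtained from its boundary by attaching $r-1$ arcs, and then one $3$-cell along the sum of the boundary spheres. That sum maps to zero in $H_2E(\tau)=\pi_2E(\tau)$, being the boundary of $[E(\tau)]$. So $\partial H\to\partial E(\tau)$ extends to a map $H\to E(\tau)$.

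This map has degree one, because it has degree one on the non-empty boundary. It is therefore surjective on homology. By duality, the reduced homology of both spaces is $\ZZ^{r-1}$, in degree $2$. As both are simply connected, the map is an equivalence. The cone on the resulting equivalence $S^3\to\partial Q(\tau)$ is the required map.
\end{proof}

\section{The dual complex}

\begin{proposition}\label{toembedding}
If a complement diagram exists, then $K$ embeds topologically in $\RR^m$.
\end{proposition}
\begin{proof}
Take the balls $W(\tau)$ of \ref{balls}. They have disjoint interiors, and $W(\rho)\subset\partial W(\tau)$ for $\rho\supsetneq\tau$. Let $\Delta(\tau)$ be the order complex of $\{\rho:\rho\supset\tau\}$. It is the cone on
\[ \dot\Delta(\tau)=\bigcup_{\rho\supsetneq\tau}\Delta(\rho). \]

We construct compatible embeddings $\Delta(\tau)\to W(\tau)$ which send $\Delta(\tau)\setminus\dot\Delta(\tau)$ to the interior. Given these for $\rho\supsetneq\tau$, their union is a map $\dot\Delta(\tau)\to\partial W(\tau)$. It is injective, since the interiors of the balls are disjoint. As $W(\tau)$ is homeomorphic to the cone on its boundary, we can extend it conically.

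The complex $\dot\Delta(\emptyset)$ is the barycentric subdivision of $K$. So $K$ embeds in $\partial W(\emptyset)\cong S^m$. The embedding misses a point because $k<m$.
\end{proof}

\chapter{Embeddings of polyhedra}\label{ch:main}

\section*{Introduction and summary}

The first section assembles the embedding criterion. The second recovers Weber's theorem from it, and spells out what it says just beyond the metastable range.

\section{The embedding criterion}

\begin{theorem}[embedding criterion]\label{main}
Let $K$ be a finite simplicial complex of dimension $k$, with $1\leq k\leq m-3$. Let $n\geq1$ satisfy
\[ (n+1)(m-k-2)\geq m-3. \]
The following are equivalent.
\begin{enumerate}
\item $K$ embeds piecewise linearly in $\RR^m$.
\item There is a functor of $\infty$-categories $\M(K)\to\M(\RR^m)$ over $\Fin$.
\item There is a functor of $\infty$-categories $\M_{\leq n}(K)\to\M(\RR^m)$ over $\Fin$.
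\item $K$ has a disc system of width $n$ in $\RR^m$.
\item $K$ has a complement diagram, in the sense of \ref{diagram}.
\end{enumerate}
\end{theorem}
\begin{proof}
An injective continuous map preserves configurations and sticky paths, so (1) implies (2). Restriction gives (3), and (3) implies (4) by \ref{todiscs}.

Assume (4). Since $m-k-2>0$, Proposition~\ref{extend} applies to every width greater than $n$. So $\DS_\infty$ is non-empty, and (5) follows from \ref{tocomplement}.

Assume (5). By \ref{toembedding}, $K$ embeds topologically in $\RR^m$. Bryant \cite{Bry} proved that a topological embedding of a polyhedron in a piecewise linear manifold, in codimension at least three, can be approximated by piecewise linear embeddings. This gives (1).
\end{proof}

For $k=0$, conditions (1), (2) and (3) hold trivially, so the statement in the introduction is true in that case as well.

\section{Relation to the deleted product}

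\begin{observation}[width two]\label{two}
The space $\DS_1$ is contractible, since $X(F)$ is contractible for a chain $F$. For $n=2$ no nest is branched, so $\DS_2\simeq\lim_{\cZ^\op}X$.

Choosing a point in the disc of each leaf does not change the homotopy type of $X(F)$. It gives a natural equivalence with $\Conf(\{\text{leaves of }F\},\RR^m)\simeq S^{m-1}$. The proof of \ref{dimension} identifies $\|\cZ\|$ with $\Omega_2^\circ$, and the set of leaves with the tautological double cover. Hence $\DS_2$ is the space of $\ZZ/2$-equivariant maps $\Conf(2,K)\to S^{m-1}$.

For $n=2$, the equivalence of (1) and (4) in \ref{main} is thus Weber's embedding theorem.
\end{observation}

The first dimensions outside that theorem are those with $2m=3k+2$, such as $4$-complexes in $\RR^7$. There a single further class decides the question.

\begin{corollary}[the secondary obstruction]
Suppose $2m=3k+2$ and $k\geq4$. Each equivariant map $\xi:\Conf(2,K)\to S^{m-1}$ determines a local system $\cL$ of infinite cyclic groups on $\Omega_3^\circ$, and a class
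\[ o(\xi)\in H^{3k}(\Omega_3;j_!\cL). \]
The complex $K$ embeds piecewise linearly in $\RR^m$ if and only if there is such a $\xi$ with $o(\xi)=0$.
\end{corollary}
\begin{proof}
The hypotheses give $m-k\geq3$ and $3m\geq4k+5$. By \ref{main}, $K$ embeds if and only if some $\xi\in\DS_2$ lifts to $\DS_3$. By \ref{two}, these $\xi$ are the equivariant maps in the statement.

For $n=3$, the value of $\Phi$ at an unbranched nest is the fibre of $S^{m-1}\vee S^{m-1}\to S^{m-1}\times S^{m-1}$. Its first non-zero homotopy group is $\pi_{2m-3}\cong\ZZ$. Let $o(\xi)\in\lim^{2m-2}\pi_{2m-3}\Phi$ be the first obstruction in the proof of \ref{extend}. Since $2m-2=3k$, Lemma~\ref{dimension} identifies this group with $H^{3k}(\Omega_3;j_!\cL)$. It also shows that all the later obstruction groups vanish.
\end{proof}

\end{document}
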